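\documentclass[12pt,a4paper]{amsart}
\usepackage{amsfonts,amsthm,amssymb,amsmath}
\usepackage[T1]{fontenc}
\usepackage[a4paper]{geometry}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fb}{\mathfrak{b}}
\newcommand{\fc}{\mathfrak{c}}
\newcommand{\fd}{\mathfrak{d}}
\newcommand{\fm}{\mathfrak{m}}
\newcommand{\fq}{\mathfrak{q}}
\newcommand{\fr}{\mathfrak{r}}
\DeclareMathOperator{\Tr}{Tr}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\phi}{\varphi}

\newtheorem{theorem}{Theorem}
\newtheorem*{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\title[The largest prime factor of a cubic polynomial]
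{The largest prime factor of an irreducible cubic polynomial exceeds $n^{31/30}$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Ermoshin showed that every monic irreducible cubic $f$ has an exponent $c>0$ such that $f(n)$ has a prime factor above $n^{1+c}$ for a positive proportion of $n$. For $X^3+2$ the record was Irving's $c=10^{-52}$, while Hooley had reached $c=1/30$, for infinitely many $n$, under an unproved hypothesis.

We prove unconditionally that an absolute constant $c>1/30$ works for all irreducible cubics, monic or not.
\end{abstract}
\maketitle

\tableofcontents

\section{Introduction}
\subsection{Historical overview}
Let $f\in\Z[X]$ be irreducible of degree at least $2$. Write $P^+(m)$ and $P^-(m)$ for the greatest and the least prime factor of $m$, with $P^-(1)=\infty$, and put
$$P(x,f)=\max_{n\le x}P^+(f(n)).$$
One expects $P(x,f)$ to have order $x^{\deg f}$, but even passing $x$ is not trivial. Chebyshev did so for $X^2+1$. After work of Nagell and Erd\H{o}s, Tenenbaum \cite{Ten} obtained $P(x,f)\gg x\exp((\log x)^A)$ for every $f$ and every $A<2-\log 4$.

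The first gain of a power is Hooley's bound $P(x,X^2+1)\gg x^{11/10}$ \cite{Ho2}. Assuming a conjectural estimate for short Kloosterman sums, his Hypothesis $R^*$, he later showed \cite{Ho3} that
$$P(x,X^3+2)\gg x^{31/30}.$$
Heath-Brown \cite{HB} removed the hypothesis at the price of the exponent $1+10^{-303}$, and his result holds for a positive proportion of $n$. Irving \cite{Irv} raised the exponent to $1+10^{-52}$. Families of quartics were treated by Dartyge, de la Bret\`eche, and Dartyge and Maynard; see \cite{DM}.

Ermoshin \cite{Erm} extended Heath-Brown's theorem to all monic irreducible cubics, with an unspecified exponent $1+c$ depending on $f$. Very recently Hu \cite{Hu} and Lee \cite{Lee} independently obtained a power gain in every degree. Lee's exponent is explicit and depends only on the degree. For cubics it has $c<10^{-93}$. To our knowledge, no unconditional value larger than Irving's has been obtained for any irreducible cubic.

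We pass Hooley's conditional exponent, for every cubic and without any hypothesis.

\begin{theorem}\label{t1}
There is an absolute constant $c>1/30$ with the following property. If $f\in\Z[X]$ is an irreducible cubic and $x\ge x_0(f)$, then $P^+(f(n))>x^{1+c}$ for at least $x/500$ integers $n\in(x,2x]$. In particular, for all large $x$,
$$P(x,f)>x^{31/30}.$$
\end{theorem}

With a smaller exponent we can cover a majority of the integers.

\begin{theorem}\label{t2}
If $f\in\Z[X]$ is an irreducible cubic and $x\ge x_0(f)$, then $P^+(f(n))>x^{57/56}$ for at least $0.54x$ integers $n\in(x,2x]$.
\end{theorem}

Conjecturally every $c<2$ holds for a positive proportion of $n$. We do not come near this. The constant $1/30$ reflects the strength of the exponential sum bounds used below and has no intrinsic meaning.

\subsection{Notation}
We may assume that $f$ is primitive, with leading coefficient $a>0$. Let $\theta$ be a root of $f$. Let $K=\Q(\theta)$, with ring of integers $\cO$, discriminant $D_K$, norm $N$ and trace $\Tr$. Fix an integral ideal $\fc$ in each ideal class, and let $\Delta$ be the product of the primes dividing $6a\operatorname{Disc}(f)\prod_\fc N\fc$. The number of roots of $f$ modulo $m$ is $\rho(m)$.

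As usual $e(t)=\exp(2\pi it)$ and $e_p(t)=e(t/p)$, and a bar denotes a modular inverse. Euler's constant is $\gamma_E$. We fix a small absolute $\epsilon>0$ and let $x\to\infty$. Implied constants may depend on $f$ and $\epsilon$, except in $O(\epsilon)$, where they are absolute. We write $A\lesssim B$ if $\limsup_{x\to\infty}A\le B+\epsilon'$, where $\epsilon'$ is independent of $f$ and tends to $0$ with $\epsilon$.

We fix smooth functions $\Psi,V\ge0$. The function $\Psi$ is supported in $[1/2,3]$, is at least $1$ on $[1,2]$, and has $\widehat\Psi(0)=\int\Psi\le1+\epsilon$. The function $V$ is supported in $[1/2,2]$ and satisfies $\sum_{j\in\Z}V(t/2^j)=1$ for $t>0$, so that $\int V(t)\,dt/t=\log2$.

\subsection{Description of the method}\label{method}
Put
$$c=\frac1{30}+\frac\epsilon4,\qquad y_0=\frac2{55}-\epsilon,\qquad y_1=\frac1{15}+\epsilon,\qquad z=\frac1{90}.$$
For $n\in(x,2x]$ and $0\le u<1$, let $f_u(n)$ be the part of $f(n)$ composed of the primes in $[x^u,x)$. Write
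$$f_u(n)=x^{1-w_u(n)},\qquad y(n)=w_0(n).$$
Thus $w_u$ is non-decreasing in $u$. We count the $n$ with $p^j\mid f(n)$ for each $p<x$, as Chebyshev did. Since $\rho(p^j)\ll1$, the prime ideal theorem gives, for fixed $u$,
\begin{equation}\label{cheb}
\sum_{n}y(n)=o(x),\qquad \sum_n\bigl(w_u(n)-y(n)\bigr)=(u+o(1))x .
\end{equation}

Let $\cG$ be the set of $n\in(x,2x]$ with $P^+(f(n))>x^{1+c}$. Let $\cB$ be the set of the other $n\in(x,2x]$ for which $f(n)$ has exactly two prime factors $\ge x$, counted with multiplicity. If these primes are $x^{1+v_1}$ and $x^{1+v_2}$, then
\begin{equation}\label{yv}
y(n)=v_1+v_2+o(1)\le 2c+o(1).
\end{equation}
Remove from $\cB$ the $n$ with $w_{\epsilon^2}(n)>y_1$, and the $n$ such that $p^2\mid f(n)$ for some $p\in[x^{\epsilon^2},x^{1/2}]$. By \eqref{cheb} and \eqref{yv}, at most $(3\epsilon+o(1))x$ integers are removed. Split the rest into four sets:
\begin{align*}
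\cB_0&:\ y\le y_0, & \cB_1&:\ y>y_0,\ w_z\le 1/20,\\
\cB_2&:\ y>y_0,\ 1/20<w_z\le y_1, & \cB_3&:\ y>y_0,\ w_z>y_1 .
\end{align*}
Finally set
$$S_i=\frac1x\sum_{n\in\cB_i}\Bigl(\frac{29}{30}+y(n)\Bigr).$$

The next lemma is a form of the observation of Heath-Brown on which \cite{HB,Irv,Erm} are based.

\begin{lemma}\label{reduction}
We have $2\,\#\cG/x\ge 29/30-(S_0+S_1+S_2+S_3)-O(\epsilon)-o(1)$.
\end{lemma}
\begin{proof}
If $f(n)$ has three prime factors $\ge x$, its other prime factors are bounded. By an upper bound sieve this happens for only $o(x)$ integers $n$. Every other $n\notin\cG\cup\cB$ has at most one prime factor $\ge x$ in $f(n)$, and so $y(n)\le-(1-c)+o(1)$. Since $y(n)\le1$ always, \eqref{cheb} gives
$$o(x)\le\#\cG+\sum_{n\in\cB}y(n)-(1-c)(x-\#\cG-\#\cB).$$
Rearranging proves the lemma.
\end{proof}

We shall bound each $S_i$ from above by a sieve. This requires a count of the divisors of $f(n)$ of size beyond $x$. Define
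$$C_f=\lim_{s\to1^+}(s-1)\prod_{p\nmid\Delta}\Bigl(1+\frac{\rho(p)}{p^s-1}\Bigr),\qquad g(d)=\prod_{p\mid d}\frac{\rho(p)}{p-1+\rho(p)},$$
and, for squarefree $d$ coprime to $\Delta$,
$$E(d,M)=\sum_n\Psi\Bigl(\frac nx\Bigr)\sum_{\substack{(m,\Delta)=1\\ dm\mid f(n)}}V\Bigl(\frac mM\Bigr)-C_f\,g(d)\,\widehat\Psi(0)\,x\log2 .$$
Call $(d,M)$ \emph{admissible} if $M\ge x^{1/2}$ and, with $H=\max(1,dM/x)$,
\begin{equation}\label{adm}
H^{55}\le x^{1-\epsilon},\qquad H^{44}d^{5/2}\le x^{1-\epsilon},\qquad d=d_1d_2\ \text{ with }\ d_1,d_2\le x^{1/5}H^{-2}.
\end{equation}

\begin{prop}
There is $\kappa=\kappa(\epsilon)>0$ such that
$$\sum_d\ \sup_{M:\ (d,M)\text{ admissible}}|E(d,M)|\ll x^{1-\kappa}.$$
\end{prop}

The Proposition is proved in Sections \ref{prelim} and \ref{remainder}. Divisors of $f(n)$ correspond to points of a three-dimensional lattice. Along a line in this lattice the relevant exponential is a Kloosterman fraction, with a modulus $q$ that depends on the line. This goes back to Hooley \cite{Ho3}. Heath-Brown's $q$-van der Corput method \cite{HB} gives cancellation when $q$ factors well. In \cite{HB,Erm} the direction of the lines is fixed, and the lines with unsuitable $q$ are discarded. That is harmless for a lower bound, but it rules out an upper bound sieve.

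We use many directions instead, and show that almost every lattice point lies on its fair share of suitable lines. Inserting a divisor count which is almost constant is a familiar device, from the Tur\'an--Kubilius inequality or from \cite{MR}. What makes it efficient here is an orthogonality between directions of which no three are coplanar (Lemma \ref{variance}).

In Section \ref{sieve} we bound $S_0$ by sifting a large prime factor, as Hooley did. For $S_1,S_2,S_3$ we sift the cofactor of $f_u(n)$. Leaving its small prime factors unsifted improves on the usual constant $2$ of the upper bound sieve. This step is similar in spirit to Chen's double sieve \cite{Wu}.

\section{Auxiliary lemmas}
\subsection{Counting ideals}
Call an ideal $\fa$ \emph{cyclic} if $(N\fa,\Delta)=1$ and the group $\cO/\fa$ is cyclic. For $p\nmid\Delta$ the prime $p$ is unramified and $\cO\otimes\Z_p=\Z_p[\theta]$. Hence the $p$-part of $\cO/\fa$ is cyclic exactly when $\fa$ generates the unit ideal in at least two of the three embeddings $K\to\overline{\Q}_p$.

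For cyclic $\fa$ there is a unique class $\nu(\fa)$ modulo $N\fa$ with $\theta\equiv\nu(\fa)\bmod\fa$. If $(m,\Delta)=1$, this gives a bijection between cyclic ideals of norm $m$ and roots of $f$ modulo $m$. A cyclic ideal has exactly one divisor of each norm dividing its own.

Let $\omega$ be Buchstab's function, so $t\omega(t)=1$ on $[1,2]$ and $(t\omega(t))'=\omega(t-1)$ for $t>2$. It tends to $e^{-\gamma_E}$. Its minimum on $[3,4]$ is $0.5608\ldots$, and the differential equation then gives
\begin{equation}\label{buch}
\omega(t)\ge0.5607\qquad(t\ge3);
\end{equation}
see \cite{CG}.

\begin{lemma}\label{means}
Let $d,m,p$ be coprime to $\Delta$, with $d$ squarefree.
\begin{enumerate}
\item $\displaystyle\sum_m\frac{\rho(dm)}{dm}V\Bigl(\frac mM\Bigr)=C_fg(d)\log2+O\bigl(d^{-1+o(1)}M^{-1/4}\bigr)$.
\item As $t\to\infty$,
$$C_f\prod_{p<t}(1-g(p))\sim\frac{e^{-\gamma_E}}{\log t},\qquad\sum_{d\le t}\frac{\rho(d)}{\phi(d)}\sim C_f\log t.$$
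\item Uniformly for $\epsilon^2\le u\le1$ and $0\le s\le1$,
$$\sum_{d\le x^s,\ P^-(d)\ge x^u}\frac{\rho(d)}{\phi(d)}=\Bigl(1+\frac su\Bigr)\omega\Bigl(1+\frac su\Bigr)+o(1).$$
The same holds with $d$ in place of $\phi(d)$.
\end{enumerate}
\end{lemma}
\begin{proof}
Since $\rho(p^j)=\rho(p)$, we have
$$\sum_m\frac{\rho(dm)}{m^s}=\prod_{p\mid d}\frac{\rho(p)}{1-p^{-s}}\prod_{p\nmid d\Delta}\Bigl(1+\frac{\rho(p)}{p^s-1}\Bigr).$$
This is $\zeta_K(s)$ times a function which is holomorphic and $\ll d^{o(1)}$ for $\Re s\ge3/4$. Its residue at $s=1$ is $C_fdg(d)$, and Mellin inversion gives (1).

The prime ideal theorem gives $\sum_{p\le t}\rho(p)/p=\log\log t+\text{const}+O(1/\log t)$. Part (2) consists of the standard consequences of this, since $(1-g(p))^{-1}=1+\rho(p)/(p-1)$. In (3) the number of prime factors of $d$ is bounded. Partial summation therefore gives
$$1+\sum_{j\ge1}\frac1{j!}\int_{\substack{t_i\ge1\\ t_1+\dots+t_j\le s/u}}\frac{dt_1\cdots dt_j}{t_1\cdots t_j}+o(1),$$
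and the main term is the usual expansion of $(1+s/u)\,\omega(1+s/u)$.
\end{proof}

\subsection{Lines in an ideal}\label{lines}
Fix one of the ideals $\fc$, and identify it with $\Z^3$ by a basis. Give its trace dual $\fc^\vee$ the dual basis, so that $\Tr(\xi\alpha)$ is the scalar product $\xi\cdot\alpha$. We write $|\cdot|$ for the Euclidean length in these coordinates.

A \emph{direction} is an element $\gamma\in\fc$ such that $\gamma\fc^{-1}$ is a prime ideal of degree one, of norm $p_\gamma\nmid\Delta$. A direction is a primitive vector. So the cross product $\alpha\mapsto\beta=\alpha\times\gamma$ identifies the lines $\alpha+\Z\gamma$ in $\fc$ with the points of
$$\Lambda_\gamma=\{\beta\in\fc^\vee:\Tr(\beta\gamma)=0\},$$
a lattice of rank $2$ and covolume $|\gamma|$. For $\beta\ne0$ put
$$\fb=\beta(\fc^\vee)^{-1},\qquad q=N\fb=|D_K\,N\fc\,N\beta|,$$
and let $r(\beta)$ be the powerful part of $q$.

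Denote conjugates by the subscripts $1,2,3$. Let $\Omega$ be the determinant of the conjugates of the basis of $\fc$, so that $\Omega^2=D_KN\fc^2$. Expanding $\det(\alpha,\gamma,\xi)=\Tr(\beta\xi)$ in terms of conjugates gives
\begin{equation}\label{conj}
\Omega\beta_1=\alpha_2\gamma_3-\alpha_3\gamma_2,\qquad
\Omega\beta_2=\alpha_3\gamma_1-\alpha_1\gamma_3,\qquad
\Omega\beta_3=\alpha_1\gamma_2-\alpha_2\gamma_1 .
\end{equation}
Apply the identity $\sum_{\rm cyc}s_1^2(s_3-s_2)=-(s_3-s_2)(s_1-s_3)(s_2-s_1)$ with $s_i=\gamma_i/\alpha_i$. We obtain
\begin{equation}\label{trace}
\Tr\Bigl(\frac{\gamma^2\beta}\alpha\Bigr)=\frac{q^*}m,\qquad\text{where }m=\frac{N\alpha}{N\fc},\quad q^*=-D_K\,N\fc\,N\beta=\pm q .
\end{equation}

The following count uses the lattice argument of Greaves \cite{Gr}.

\begin{lemma}\label{powerful}
For any ideal $\fr$ the index of $\Lambda_\gamma\cap\fr\fc^\vee$ in $\Lambda_\gamma$ is $N\fr/s$, where $s$ is the largest rational integer dividing $\fr\gamma\fc^{-1}$. Moreover, uniformly in $\gamma$,
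$$\sum_{\beta\in\Lambda_\gamma,\ 0<|\beta|\le U}r(\beta)^{1/8}\ll U^{o(1)}\Bigl(\frac{U^2}{|\gamma|}+U^{15/8}\Bigr).$$
\end{lemma}
\begin{proof}
The map $\beta\mapsto\Tr(\beta\gamma)$ sends $\fc^\vee$ onto $\Z$, with kernel $\Lambda_\gamma$. It sends the sublattice $\fr\fc^\vee$, of index $N\fr$, onto $s\Z$, where $s$ is maximal with $\gamma/s\in\fr^{-1}\fc$. This proves the first claim.

If $N\fr=r$, then $s^3\mid rp_\gamma$, so the index is at least $r^{2/3}(r,p_\gamma)^{-1/3}$. A plane lattice of covolume $A$ has $O(1+U^2/A)$ primitive vectors of length at most $U$. Hence the primitive $\beta$ contribute
$$\ll U^{o(1)}\sum_{\substack{r\ll U^3\\ r\text{ powerful}}}r^{1/8}\Bigl(1+\frac{U^2(r,p_\gamma)^{1/3}}{|\gamma|\,r^{2/3}}\Bigr)\ll U^{o(1)}\Bigl(U^{15/8}+\frac{U^2}{|\gamma|}\Bigr).$$
For the other $\beta$, use $r(j\beta)\le j^4r(\beta)$ and the convergence of $\sum_j j^{1/2-15/8}$.
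\end{proof}

\subsection{The roots of $f$ along a line}
The next lemma plays the role of the elimination of $a_0$ in \cite[\S2.4]{Erm}; compare also \cite[Lemma 3.1]{Lee}. It applies to any direction, and it includes the points at which the ideal is not cyclic.

\begin{lemma}\label{phase}
Let $\gamma$ be a direction and $\alpha\in\fc$, with $\beta=\alpha\times\gamma\ne0$. Let $h\in\Z$, and let $\fd$ be cyclic of norm $d$. Put $\alpha(t)=\alpha+t\gamma$, $\fm_t=\alpha(t)\fc^{-1}$ and $m_t=N\alpha(t)/N\fc$. There are functions $\psi_p$ on $\Z$, bounded by $1$, such that for $m_t>0$
$$\mathbf 1_{\fd\fm_t\text{ cyclic}}\;e\Bigl(\frac{h\nu(\fd\fm_t)}{dm_t}\Bigr)=e\Bigl(\frac{h\Tr(\theta\gamma^2\beta/\alpha(t))}{dq^*}\Bigr)\prod_p\psi_p(t),$$
and which have the following properties.
\begin{enumerate}
\item The $p$-part of $a\Delta dq$ is a period of $\psi_p$. If $p\nmid\Delta dq$, then $\psi_p=1$.
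\item If $p\,\|\,q$ and $p\nmid\Delta dh$, then there are $t_p$ and $c_p\not\equiv0\bmod p$ such that $\psi_p(t)=e_p\bigl(c_p\overline{(t-t_p)}\bigr)$ for $t\not\equiv t_p\bmod p$, and $\psi_p(t_p)=0$.
\end{enumerate}
\end{lemma}
\begin{proof}
Let $\chi_p(\xi)=e(\{\xi\}_p)$, where $\{\xi\}_p$ is the $p$-adic fractional part. Then $e(\xi)=\prod_p\chi_p(\xi)$ for $\xi\in\Q$. By \eqref{trace}, for any $\nu\in\Q_p$,
\begin{equation}\label{split}
\frac{\nu}{dm_t}-\frac{\Tr(\theta\gamma^2\beta/\alpha(t))}{dq^*}=\frac1{dq^*}\sum_{i=1}^3\frac{(\nu-\theta_i)\gamma_i^2\beta_i}{\alpha_i(t)},
\end{equation}
where the conjugates are taken in $\overline\Q_p$. Let $A_p(\nu,t)\in\Q_p$ denote this quantity.

Put $\psi_p(t)=0$ if $p\mid(\Delta,m_t)$, or if $p\nmid\Delta$ and the $p$-part of $\cO/\fd\fm_t$ is not cyclic. Otherwise put $\psi_p(t)=\chi_p(hA_p(\nu_p,t))$, with $\nu_p$ chosen as follows. If $p\nmid dm_t$, take $\nu_p=0$. If $p\mid dm_t$, there is a unique embedding $j$ in which $\fd\fm_t$ is not the unit ideal, and we take $\nu_p=\theta_j\in\Z_p$. When $\fd\fm_t$ is cyclic we have $(\nu(\fd\fm_t)-\nu_p)/(dm_t)\in\Z_p$ for every $p$. The displayed identity follows.

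(1) The case distinction and $\nu_p$ depend only on $t\bmod p$. Also
$$\frac1{\alpha(t+s)}-\frac1{\alpha(t)}=-\frac{s\gamma}{\alpha(t)\alpha(t+s)}.$$
For $p\nmid\Delta$, the term $i=j$ of \eqref{split} vanishes, and the other terms have integral numerators and unit denominators. This gives the period when $p\mid dq$. If $p\nmid\Delta dq$, then by \eqref{conj} no two of the $\alpha_i(t)$ are non-units, and so $\psi_p=1$. For $p\mid\Delta$ and $p\nmid m_t$, the element $\alpha(t)$ generates $\fc$ locally at $p$. If $p\mid s$, replacing $t$ by $t+s$ changes $\Tr(\theta\gamma^2\beta/\alpha(t))$ by an element of $s\Tr(\theta\fc\fc^\vee)\Z_p\subset sa^{-1}\Z_p$. This gives the period for $p\mid\Delta$.

(2) Exactly one $\beta_i$ is a non-unit, say $\beta_3$. The third embedding is then fixed by the Galois group, so $\theta_3\in\Z_p$. At most one $\gamma_i$ is a non-unit. If it were $\gamma_1$, then \eqref{conj} would give $\alpha_1\equiv0$ and then $\beta_2\equiv0\bmod p$, which is false. So $\gamma_1$ is a unit, and likewise $\gamma_2$. Hence $\alpha_i(t)\equiv\gamma_i(t-t_p)\bmod p$ for $i=1,2$, with a common $t_p$, which lies in $\F_p$ by Galois invariance.

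For $t\equiv t_p$ we get $\psi_p(t)=0$. For other $t$ we may take $\nu_p=\theta_3$, whether or not $p\mid m_t$. Since $\gamma_1\beta_1+\gamma_2\beta_2=-\gamma_3\beta_3\equiv0$, the sum in \eqref{split} is congruent to $(\theta_2-\theta_1)\gamma_1\beta_1/(t-t_p)$. The numerator is a unit, and (2) follows.
\end{proof}

\subsection{A $q$-van der Corput estimate}
We need a variant of \cite[Theorem 2]{HB} in which all but one of the periodic factors are arbitrary. The proof is Heath-Brown's.

\begin{lemma}\label{vdc}
Let $k\in\{2,3\}$ and $Y,Z\ge1$. Let $\phi_1,\dots,\phi_k,\phi_*$ be functions on $\Z$, bounded by $1$, with periods $n_1,\dots,n_k,n_*$, where $n_i\ll YZ^{-2^i}$. Let $q_0$ be squarefree and coprime to $6n_1\cdots n_kn_*$. Let $\phi_0=\prod_{p\mid q_0}\psi_p$, with each $\psi_p$ of the form in Lemma \ref{phase}(2). Then for any interval $I$ of length $O(Y)$,
$$\sum_{t\in I}\phi_0\phi_*\phi_1\cdots\phi_k(t)\ll q_0^{o(1)}\,Y\biggl(\frac1Z+\Bigl(q_0^{-1/2}+\frac{n_*q_0^{1/2}}Y\Bigr)^{1/2^k}\biggr).$$
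\end{lemma}
\begin{proof}
Write $\partial_sv(t)=v(t+s)\overline{v(t)}$. Suppose that $|u|,|v|\le1$, that $u$ has period $n$, that $v$ is supported on an interval of length $O(Y)$, and that $Jn\ll Y$. From $J\sum uv=\sum_tu(t)\sum_{j\le J}v(t+jn)$ and Cauchy's inequality,
$$\Bigl|\frac1Y\sum_tu(t)v(t)\Bigr|^2\ll\frac1J+\frac1J\sum_{j\le J}\Bigl|\frac1Y\sum_t\partial_{jn}v(t)\Bigr|.$$
Apply this for $i=1,\dots,k$ in turn, with $n=n_i$ and $J=J_i=\lfloor Z^{2^i}\rfloor$. If $\Sigma$ is the sum in the lemma, then $|\Sigma/Y|^{2^k}$ is bounded by a constant times $Z^{-2^k}$ plus the mean over $j_i\le J_i$ of
\begin{equation}\label{diff}
\Bigl|\frac1Y\sum_t\partial_{j_1n_1}\cdots\partial_{j_kn_k}(\phi_0\phi_*\mathbf 1_I)(t)\Bigr|.
\end{equation}

Let $p\mid q_0$ with $p\nmid j_1\cdots j_k$. The polynomial $\prod_i(1-X^{j_in_i})\in\F_p[X]$ vanishes at $1$ to order $k<p$, so it is not divisible by $X^p-1$. Hence the $k$-fold difference of $1/(t-t_p)$ has at least one pole. It has at most $2^k$ poles, all simple. By Weil's bound, the complete sum of the differenced $\psi_p$ against any additive character is $O(p^{1/2})$. At the other primes of $q_0$ we use the trivial bound.

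Now split the sum in \eqref{diff} into classes modulo $n_*$, and complete each part modulo $q_0$. This bounds \eqref{diff} by
$$q_0^{o(1)}(q_0,j_1\cdots j_k)^{1/2}\bigl(q_0^{-1/2}+n_*q_0^{1/2}/Y\bigr).$$
The mean of the greatest common divisor is at most $\tau(q_0)^k$.
\end{proof}

\subsection{Sieve weights}
We use two standard sieves for the density $g$; see \cite[Chapters 7, 11 and 12]{FI}. All moduli here are squarefree and coprime to $\Delta$.

Let $\mathcal P$ be a set of primes and $U\ge1$. Selberg's weights $\lambda_d$ are supported on the $d\le U$ composed of primes in $\mathcal P$. They satisfy $\lambda_1=1$, $|\lambda_d|\le1$ and
\begin{equation}\label{selberg}
\sum_{d_1,d_2}\lambda_{d_1}\lambda_{d_2}g([d_1,d_2])=\Bigl(\sum_{d\le U,\ p\mid d\Rightarrow p\in\mathcal P}\frac{\rho(d)}{\phi(d)}\Bigr)^{-1}.
\end{equation}

The Rosser--Iwaniec upper bound weights $\lambda_d^+$ for the primes below $x^u$, with level $x^{5u}$, are bounded by $1$. The sum $\sum_{d\mid m}\lambda_d^+$ is non-negative, and it equals $1$ if $P^-(m)\ge x^u$. By Lemma \ref{means}(2), uniformly for $u\ge\epsilon^2$,
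\begin{equation}\label{rosser}
C_f\sum_d\lambda^+_dg(d)\le\frac{(F(5)+o(1))e^{-\gamma_E}}{u\log x},
\end{equation}
where
$$F(5)=\frac{2e^{\gamma_E}}5\Bigl(1+\int_2^4\frac{\log(t-1)}t\,dt\Bigr)=1.001740\ldots$$

\section{Preliminaries of the proof}\label{prelim}
We begin the proof of the Proposition. Let $\delta>0$ be small in terms of $\epsilon$.

\subsection{Passing to a lattice}
For cyclic $\fa$ put
\begin{align}
R(\fa)&=\sum_{n\equiv\nu(\fa)\bmod N\fa}\Psi\Bigl(\frac nx\Bigr)-\frac{x\widehat\Psi(0)}{N\fa}\notag\\
&=\frac x{N\fa}\sum_{h\ne0}\widehat\Psi\Bigl(\frac{hx}{N\fa}\Bigr)e\Bigl(\frac{h\nu(\fa)}{N\fa}\Bigr),\label{poisson}
\end{align}
where the second line is Poisson summation. Put $R(\fa)=0$ for other $\fa$. By Lemma \ref{means}(1), $E(d,M)$ equals $\sum_{N\fd=d}\sum_\fm V(N\fm/M)R(\fd\fm)$, up to errors whose sum over $d$ is $O(x^{7/8+o(1)})$.

For each $d$ choose an admissible $M_d$, a factorization $d=d_1d_2$ as in \eqref{adm}, and a sign $s_d$. At the cost of a power of $\log x$ we may restrict to $d_1\asymp D_1$, $d_2\asymp D_2$ and $M_d\asymp M$. Put $D=D_1D_2$ and
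$$\cR(\fm)=\sum_ds_d\sum_{N\fd=d}V(N\fm/M_d)R(\fd\fm).$$
It is enough to show that $\sum_\fm\cR(\fm)\ll x^{1-\delta/3}$.

In \eqref{poisson} the terms with $|h|>H_1=x^{\delta-1}DM$ are negligible. So we may assume that $H_1\ge1$.

The divisor bound gives $\cR(\fm)\ll x^{o(1)}(k(\fm)+x/M)$ for cyclic $\fm$ with $N\fm\asymp M$, and $\cR(\fm)=0$ otherwise. Here $k(\fm)$ counts the positive $n\le3x$ with $n\equiv\nu(\fm)\bmod N\fm$. We have $k(\fm)\ll1+x/M$ and $\sum_\fm k(\fm)\ll x^{1+o(1)}$. Therefore
\begin{equation}\label{L2}
\sum_\fm|\cR(\fm)|^2\ll x^{1+o(1)}(1+x/M).
\end{equation}

We treat each ideal class separately, and write $\fm=\alpha\fc^{-1}$ with $\alpha\in\fc$. By the unit theorem there is a smooth function $W_0\ge0$ on $(K\otimes\R)^\times$ such that $\sum_{u\in\cO^\times}W_0(u\xi)=1$ for all $\xi$. We can take it invariant under positive scalars, compactly supported modulo them, and supported where the norm is positive. Put $B=M^{1/3}$. After a further finite partition of unity, it suffices to bound
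$$\Sigma=\sum_{\alpha\in\fc}W(\alpha/B)\,\cR(\alpha\fc^{-1}),$$
where $0\le W\le W_0$ is smooth and compactly supported in a small open set $\cU$.

For each invertible $\xi\in K\otimes\R$, the product $\xi\times\xi'$ is invertible for generic $\xi'$, by \eqref{conj}. By compactness we may therefore arrange the following. There is a non-empty open set $\cU'$ such that all conjugates of $\xi$, $\xi'$ and $\xi\times\xi'$ have size $\asymp1$ for $\xi\in\cU$ and $\xi'\in\cU'$.

\subsection{The parameters}
Set $H=\max(1,DM/x)$ and
$$Z=x^{3\delta}H,\qquad T=\lceil x^\delta(1+M/x)\rceil,\qquad G=x^\delta T^{2/3},\qquad Y=B/G .$$
We shall use $T$ directions of size $G$, so our lines have length $Y$, and on each suitable line we shall save a factor $Z$. Note that $G^3\ll x^{-7\delta}Z^4$. Take $k=2$ if $M>x$ and $k=3$ if $M\le x$. Put $D_3=1$.

\begin{lemma}\label{param}
If $\delta$ is small enough in terms of $\epsilon$, then
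\begin{enumerate}
\item $B\ge x^{5\delta}G^{10}Z^{2^{k+1}}$;
\item $Y\ge D_iZ^{2^i+4}$ for $1\le i\le k$;
\item $B^{k-1}\ge DG^{k+5}Z^{2^{k+2}-2}$.
\end{enumerate}
\end{lemma}
\begin{proof}
Write $H=x^\eta$ and $D=x^\ell$. We compare exponents of $x$ and ignore terms $O(\delta)$, since each inequality will hold with a margin $\gg\epsilon$. The exponent of $B$ is $(1+\eta-\ell)/3$, and that of $Z$ is $\eta$. By \eqref{adm}, $55\eta\le1-\epsilon$ and $44\eta+5\ell/2\le1-\epsilon$.

Suppose $M>x$. Then $\ell\le\eta$, the exponent of $G$ is $2(\eta-\ell)/3$, and $B\ge x^{1/3}$. So (1) follows from $44\eta<1$, and (2) from $29\eta<1$. Inequality (3) reads
$$1+\eta-\ell>3\ell+14(\eta-\ell)+42\eta,$$
that is, $55\eta-10\ell<1$.

Suppose $M\le x$. Then $G=x^{O(\delta)}$, and the exponent of $B$ is at least $1/5+31\eta/5+\epsilon/8$. This exceeds $16\eta$, which gives (1) and the case $i=3$ of (2). The cases $i=1,2$ follow from $D_i\ll x^{1/5-2\eta}$. Inequality (3) reads $\frac23(1+\eta-\ell)>\ell+30\eta$, that is, $44\eta+5\ell/2<1$.
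\end{proof}

Put $Q=BG^5Z^{2^{k+1}}$. Then $Q\ge Z^{4k}$. By parts (2) and (3) of the lemma we can choose $Q_1,\dots,Q_k$ with
\begin{equation}\label{Qi}
Q_1\cdots Q_k=Q,\qquad Z^4\le Q_i\le\frac{Y}{D_iZ^{2^i}} .
\end{equation}
Let $\mathcal Q$ be the set of products $\fq=\fq_1\cdots\fq_k$ of prime ideals of degree one with distinct norms $N\fq_i\in(Q_i,2Q_i]$. It has $\gg Q(\log x)^{-k}$ elements.

\subsection{The directions}
\begin{lemma}\label{general}
There is a set $\Gamma\subset G\cU'$ of $T$ directions, any three of which are linearly independent.
\end{lemma}
\begin{proof}
By Hecke's equidistribution theorem for prime ideals \cite{He}, the region $G\cU'$ contains $\gg G^3/\log G$ directions. The number of singular $3\times3$ integer matrices with entries $O(G)$ is $O(G^6\log G)$ \cite{Ka}. Choose $2T$ of these directions independently at random. The expected number of dependent triples is $\ll T^3G^{-3}(\log G)^4=o(T)$. Take a choice with at most $T$ such triples, and delete one member of each.
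\end{proof}

By \cite{BHPT}, a set of lattice vectors of length $O(G)$ with this independence property has $O(G^{3/2})$ elements. So $G$ cannot be taken substantially smaller.

For $\gamma\in\Gamma$ and $\fq\in\mathcal Q$ put
$$\cL_{\gamma,\fq}=\{\alpha\in\fc:\ \alpha\times\gamma\in\fq\fc^\vee\}.$$
This lattice contains $\gamma$. Since $p_\gamma\ll G^3=o(Q_i)$, Lemma \ref{powerful} shows that its index is $N\fq$. Call $\fq$ \emph{regular} for $\gamma$ if the dual lattice $\cL^*_{\gamma,\fq}$ has no non-zero vector of length at most
$$\varrho=x^{2\delta}G^3/B.$$

\begin{lemma}\label{regular}
For each $\gamma\in\Gamma$, all but $O(Qx^{-\delta/2})$ of the $\fq\in\mathcal Q$ are regular.
\end{lemma}
\begin{proof}
Let $\xi\in\cL_{\gamma,\fq}^*$ with $0<|\xi|\le\varrho$. The integer $\xi\cdot\gamma$ is $O(G\varrho)$, which is $o(1)$ by Lemma \ref{param}(1). So it vanishes. By \eqref{conj}, $\cL_{\gamma,\fq}$ contains $(N\fq)\fq^{-1}\fc$. Taking duals gives $(N\fq)\xi\in\fq\fc^\vee$.

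Thus $\beta=(N\fq)\xi$ is a non-zero point of $\Lambda_\gamma$ with $|\beta|\ll Q\varrho$ and $\fq\mid\fb$. There are $O(Q^2\varrho^2/G+Q\varrho)$ such points, and each accounts for $x^{o(1)}$ ideals $\fq$. Finally, Lemma \ref{param}(1) gives $\varrho\le x^{-\delta}$ and
$$Q\varrho^2/G=x^{4\delta}G^{10}Z^{2^{k+1}}/B\le x^{-\delta}.\qedhere$$
\end{proof}

Define
$$\Theta_\gamma(\alpha)=\Bigl(\sum_{\fq\text{ regular}}\frac1{N\fq}\Bigr)^{-1}\sum_{\fq\text{ regular}}\mathbf 1_{\alpha\in\cL_{\gamma,\fq}},\qquad\Theta=\frac1T\sum_{\gamma\in\Gamma}\Theta_\gamma .$$
The function $\Theta_\gamma$ is constant on each line $\alpha+\Z\gamma$. For $\alpha\in B\cU$ we have $\alpha\times\gamma\neq0$, so Lemma \ref{regular} and the divisor bound give $\Theta_\gamma(\alpha)\ll x^{o(1)}$.

\section{Bounding the remainder terms}\label{remainder}
We write $\Sigma=\Sigma'+\Sigma''$, where $\Sigma'$ carries the extra weight $1-\Theta(\alpha)$ and $\Sigma''$ carries the extra weight $\Theta(\alpha)$.

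\subsection{The sum $\Sigma'$}
\begin{lemma}\label{variance}
We have $\displaystyle\sum_{\alpha\in\fc}W(\alpha/B)\,|\Theta(\alpha)-1|^2\ll x^{o(1)}M/T$.
\end{lemma}
\begin{proof}
Let $\Phi$ be smooth, compactly supported in $\cU$, and equal to $1$ on the support of $W$. Put $u_\gamma(\alpha)=\Phi(\alpha/B)(\Theta_\gamma(\alpha)-1)$. Then $\|u_\gamma\|_2^2\ll x^{o(1)}M$.

By the choice of normalization, $\Theta_\gamma-1$ is a linear combination of characters $e(\xi\cdot\alpha)$ with $\xi\in\cL^*_{\gamma,\fq}\setminus\Z^3$ and $\fq$ regular. Let $\Xi_\gamma\subset\R^3/\Z^3$ be the set of points within $x^\delta/B$ of such a $\xi$. Outside $\Xi_\gamma$ the Fourier transform of $u_\gamma$ is $O(x^{-100})$.

We claim that no point lies in three of the sets $\Xi_\gamma$. Suppose that one does, for directions $\gamma,\gamma',\gamma''$, and let $\xi\in\cL_{\gamma,\fq}^*\setminus\Z^3$ be the nearby frequency belonging to $\gamma$. Each frequency has an integral scalar product with its own direction. Hence $\xi\cdot\gamma$, $\xi\cdot\gamma'$ and $\xi\cdot\gamma''$ are all within $O(x^\delta G/B)$ of integers.

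Let $j=\det(\gamma,\gamma',\gamma'')$, so that $0<|j|\ll G^3$. By Cramer's rule, $j\xi$ is within $O(x^\delta G^3/B)=o(\varrho)$ of a point of $\Z^3$. The difference lies in $\cL^*_{\gamma,\fq}$, and $\fq$ is regular, so $j\xi\in\Z^3$. Also $(N\fq)\xi\in\Z^3$, and every prime factor of $N\fq$ exceeds $|j|$. Hence $\xi\in\Z^3$, a contradiction.

Parseval's identity now gives
$$\Bigl\|\sum_\gamma u_\gamma\Bigr\|_2^2\ll\sum_\gamma\|u_\gamma\|_2^2+1\ll x^{o(1)}TM.$$
Dividing by $T^2$ proves the lemma.
\end{proof}

Since $W\le W_0$, Cauchy's inequality, \eqref{L2} and Lemma \ref{variance} give
\begin{equation}\label{sigma1}
\Sigma'\ll x^{1+o(1)}\Bigl(\frac{1+M/x}T\Bigr)^{1/2}\ll x^{1-\delta/2+o(1)} .
\end{equation}

\subsection{The sum $\Sigma''$}
Fix $\gamma\in\Gamma$, and take a line $\alpha+\Z\gamma$ which meets $B\cU$ and on which $\Theta_\gamma\neq0$. Then $|\beta|\ll BG$ and $q\asymp B^3G^3$. Also $q$ is divisible by distinct primes $p_i\in(Q_i,2Q_i]$, for $1\le i\le k$. The $t$ with $\alpha(t)\in B\cU$ lie in an interval of length $O(Y)$.

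\begin{lemma}\label{online}
Let $\fd$ be a cyclic ideal occurring in $\cR$, and let $0<|h|\le H_1$. For any interval $I$ of length $O(Y)$,
$$\sum_{t\in I}\prod_p\psi_p(t)\ll x^{o(1)}\,r(\beta)^{1/8}(q,dh)^{1/2}\,\frac YZ .$$
\end{lemma}
\begin{proof}
Write $r=r(\beta)$ and $s=(q,dh)$. If some $p_i$ divides $rs$, the bound is trivial, because $p_i\ge Z^4$. Suppose that none does.

Factor $q=p_1\cdots p_k\,q_0\,q'$, where $q'$ is the part of $q$ composed of primes dividing $\Delta rs$. Then $q_0$ is squarefree and $q'\ll rs$. Moreover
$$q_0\asymp\frac{B^3G^3}{Qq'}=\frac{Y^2Z^{-2^{k+1}}}{q'} .$$
We group the factors $\psi_p$ as follows, with $d_3=1$.
\begin{itemize}
\item $\phi_0$ takes the primes dividing $q_0$.
\item For $1\le i\le k$, $\phi_i$ takes the primes dividing $n_i=p_id_i/(d_i,q)$.
\item $\phi_*$ takes the primes dividing $\Delta q'$.
\end{itemize}
By Lemma \ref{phase}, all other $\psi_p$ are $1$, and $\phi_0$ has the form required in Lemma \ref{vdc}. The function $\phi_i$ has period $n_i$, and $n_i\ll YZ^{-2^i}$ by \eqref{Qi}. The function $\phi_*$ has a period $n_*\ll q's$ coprime to $q_0$.

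Lemma \ref{param}(1) gives $Y\ge Z^{2^{k+1}}$. Therefore
$$q_0^{-1/2}+\frac{n_*q_0^{1/2}}Y\ll q'^{\,1/2}s\,Z^{-2^k}\ll r^{1/2}s^{3/2}Z^{-2^k}.$$
Since $2^k\ge4$, Lemma \ref{vdc} gives the result.
\end{proof}

Insert \eqref{poisson}, truncated at $|h|\le H_1$, into $\Sigma''$, and apply Lemma \ref{phase} on each line. The first factor on the right of that lemma is $1+O(H_1/M)$, because
$$\Tr(\theta\gamma^2\beta/\alpha(t))\ll G^3,\qquad q\asymp MG^3.$$
As $H_1/M\le1/Z$, replacing it by $1$ costs less than the bound of Lemma \ref{online}. The smooth weight
$$W\Bigl(\frac{\alpha(t)}B\Bigr)V\Bigl(\frac{m_t}{M_d}\Bigr)\frac x{dm_t}\widehat\Psi\Bigl(\frac{hx}{dm_t}\Bigr)$$
has supremum and total variation $O(x/(DM))$. By partial summation,
$$\Sigma''\ll1+\frac{x^{1+o(1)}}{DM}\cdot\frac YZ\,\max_{\gamma\in\Gamma}\sum_{\substack{\beta\in\Lambda_\gamma\\0<|\beta|\ll BG}}r(\beta)^{1/8}\sum_{d\ll D}\ \sum_{0<|h|\le H_1}(q,dh)^{1/2}.$$
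The two inner sums together are $\ll x^{o(1)}DH_1$. Since $B\ge G^7$, Lemma \ref{powerful} bounds the sum over $\beta$ by $x^{o(1)}B^2G=x^{o(1)}M/Y$. Hence
$$\Sigma''\ll x^{1+o(1)}H_1/Z\ll x^{1-2\delta+o(1)} .$$
Together with \eqref{sigma1}, this proves the Proposition. \qed

\section{Treating $S_0$, $S_1$, $S_2$ and $S_3$}\label{sieve}
\subsection{Primes just above $x$}
\begin{lemma}\label{large}
Let $A$ be the number of $n\in(x,2x]$ such that $f(n)$ has a prime factor in $[x,x^{56/55-\epsilon/3}]$. Then
$$\frac Ax\lesssim\frac5{44}\log5<0.1829 .$$
\end{lemma}
\begin{proof}
Let $P=x^{1+v}$ be a power of $2$, with $-o(1)\le v\le1/55-\epsilon/3+o(1)$. Put $\ell=\frac25(1-\epsilon-44\max(v,0))$. Take Selberg's weights for all primes not dividing $\Delta$, with $U=x^{\ell/2}$. Then
$$\sum_{x<n\le2x}\ \sum_{p\mid f(n)}V\Bigl(\frac pP\Bigr)\le\sum_n\Psi\Bigl(\frac nx\Bigr)\sum_{\substack{m\mid f(n)\\(m,\Delta)=1}}V\Bigl(\frac mP\Bigr)\Bigl(\sum_{d\mid m}\lambda_d\Bigr)^2 .$$
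Expanding the square leads to the pairs $(d,P/d)$ with $d=[d_1,d_2]$. These are admissible, since $d\le x^\ell$ and $d_1,d_2\le x^{\ell/2}\le x^{1/5-2\max(v,0)}$. By the Proposition, \eqref{selberg} and Lemma \ref{means}(2), the right side is
$$(1+o(1))\,\widehat\Psi(0)\,\frac{x\log2}{\log x}\cdot\frac2\ell .$$
Consecutive values of $v$ differ by $\log2/\log x$. Summing over $P$ gives
$$\frac Ax\lesssim\int_0^{1/55}\frac{5\,dv}{1-44v}=\frac5{44}\log5 .\qedhere$$
\end{proof}

By \eqref{yv}, every $n\in\cB_0$ is counted by $A$. Hence
\begin{equation}\label{S0}
S_0\lesssim\Bigl(\frac{29}{30}+\frac2{55}\Bigr)\frac5{44}\log5<0.1835 .
\end{equation}

\begin{proof}[Proof of Theorem \ref{t2}]
Among the $n\in(x,2x]$ with $P^+(f(n))\le x^{57/56}$, let $A_1x$ have $P^+(f(n))\ge x$ and let $A_2x$ have $P^+(f(n))<x$. Lemma \ref{large} gives $A_1\le0.183$, for small $\epsilon$ and large $x$.

All but $o(x)$ integers of the first kind have at most two prime factors $\ge x$ in $f(n)$, and so have $1-y(n)\ge27/28-o(1)$. Those of the second kind have $1-y(n)=3+o(1)$. Since $1-y(n)\ge0$ always, \eqref{cheb} gives $\frac{27}{28}A_1+3A_2\le1+o(1)$. Therefore
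$$A_1+A_2\le\frac13+\frac{19}{28}\cdot0.183+o(1)<0.46 .\qedhere$$
\end{proof}

\subsection{Sifting the cofactor}
Let $M=x^{1-w}$ be a power of $2$, and let $b=x^\sigma$ be squarefree. Let $u_1,u_2$ be numbers, which may depend on $b$, with $\epsilon^2\le u_2\le u_1\le z$ and $P^-(b)\ge x^{u_2}$. Assume that
\begin{equation}\label{range}
w-\sigma\ge0.036,\qquad\sigma\le0.014,\qquad w\le0.08,\qquad w+5u_1\ge0.065 .
\end{equation}
Let $\mathcal N(b,M)$ be the sum of $V(m/M)$ over all $n\in(x,2x]$ and all factorizations
$$f(n)=b\,m\,l$$
in which $P^-(m)\ge x^{u_1}$ and $l$ has no prime factor in $[x^{u_2},x)$.

\begin{lemma}\label{cofactor}
Put $\kappa_0=1.0031$. Apart from errors whose sum over all $b$ and $M$ is $o(x)$,
$$\mathcal N(b,M)\le\frac{x\log2}{\log x}\cdot\frac{\rho(b)}b\cdot\frac{u_2}{u_1}\cdot\frac{93\kappa_0(1+O(\epsilon))}{1+44w-\frac{25}2u_1-\frac{93}2\sigma+93u_2}.$$
\end{lemma}
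\begin{proof}
Define $t$, $\eta$ and $\ell$ by
$$\eta=t+\sigma-w,\qquad\ell=t+\sigma+5u_1,\qquad44\eta+\tfrac52\ell=1-\epsilon .$$
Solving these equations,
$$\tfrac{93}2t=1-\epsilon+44w-\tfrac{25}2u_1-\tfrac{93}2\sigma,\qquad\tfrac{93}2\eta=1-\epsilon-\tfrac52(w+5u_1).$$
From \eqref{range} we get $0.014\le\eta\le0.0181$ and $t\ge0.05$. It follows that $55\eta\le1-\epsilon$, that $\ell\le1/5-2\eta$, and that $t\ge4u_2$.

Sift $m$ with the weights $\lambda^+$ for $u=u_1$. Sift $l$ with Selberg's weights for the primes $p\ge x^{u_2}$, with $U=x^{t/2}$. This gives
$$\mathcal N(b,M)\le\sum_{d_0,d_1,d_2}\lambda^+_{d_0}\lambda_{d_1}\lambda_{d_2}\sum_n\Psi\Bigl(\frac nx\Bigr)\sum_{\substack{(m',\Delta)=1\\ dm'\mid f(n)}}V\Bigl(\frac{m'}{M/d_0}\Bigr),$$
where $d=d_0\,b\,[d_1,d_2]$.

If $d$ is not squarefree, then $p^2\mid f(n)$ for some $p\in[x^{\epsilon^2},x^{1/2}]$. By the divisor bound, such terms contribute $O(x^{1-\epsilon^2+o(1)})$ in total over all $b$ and $M$.

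If $d$ is squarefree, then $d\le x^\ell$ and $dM/d_0\le x^{1+\eta}$. So $(d,M/d_0)$ is admissible, with the factorization $d=d\cdot1$. Each $d$ arises $x^{o(1)}$ times over all $b$ and $M$, so the Proposition disposes of the remainders.

In the main term, $g(d)=g(d_0)g(b)g([d_1,d_2])$. We restore the terms of this product in which two of $d_0$, $b$, $[d_1,d_2]$ share a prime. That prime is at least $x^{\epsilon^2}$, so the total cost is again $O(x^{1-\epsilon^2+o(1)})$. Now apply \eqref{selberg}, \eqref{rosser}, Lemma \ref{means}(3) and \eqref{buch}. The main term is at most
$$(1+o(1))\,\widehat\Psi(0)\,\frac{x\log2}{\log x}\,g(b)\,\frac{F(5)e^{-\gamma_E}}{u_1}\cdot\frac{2u_2}{0.5607\,(t+2u_2)} .$$
Finally $g(b)\le\rho(b)/b$ and $F(5)e^{-\gamma_E}/0.5607<\kappa_0$.
\end{proof}

We apply the lemma three times. Each time \eqref{range} holds for small $\epsilon$, and the sum over $M$ becomes an integral over $w$.

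\subsection{The sum $S_1$}
For $n\in\cB_1$ take
$$u_1=z,\qquad u_2=\epsilon^2,\qquad m=f_z(n),\qquad b=f_{\epsilon^2}(n)/f_z(n).$$
The number $b$ is squarefree, because of the integers removed from $\cB$. Put $v=w-\sigma$. Up to $o(1)$ we have $v=w_{\epsilon^2}(n)\ge y(n)>y_0$ and $v+\sigma\le1/20$.

By Lemma \ref{means}(3), the masses $u_2\rho(b)/b$ placed at the points $\sigma$ converge weakly to $e^{-\gamma_E}d\sigma$, as $x\to\infty$ and then $\epsilon\to0$. Lemma \ref{cofactor} therefore gives
$$S_1\lesssim\kappa_0\,\frac{93e^{-\gamma_E}}z\int_{2/55}^{1/20}\int_0^{1/20-v}\frac{\frac{29}{30}+v}{\frac{31}{36}+44v-\frac52\sigma}\,d\sigma\,dv .$$
Replace $\sigma$ by $1/20-v$ in the denominator. The remaining integral is elementary:
$$\int_{2/55}^{1/20}\frac{(\frac1{20}-v)(\frac{29}{30}+v)}{\frac{53}{72}+\frac{93}2v}\,dv=3.5611\ldots\times10^{-5}.$$
Since $93e^{-\gamma_E}/z=4699.41\ldots$, we obtain
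\begin{equation}\label{S1}
S_1\lesssim0.1674\,\kappa_0 .
\end{equation}

\subsection{The sum $S_2$}
For $n\in\cB_2$ take $u_1=u_2=z$, $m=f_z(n)$ and $b=1$. Since $y(n)\le w_z(n)$,
\begin{align}
S_2&\lesssim93\kappa_0\int_{1/20}^{1/15}\frac{\frac{29}{30}+w}{\frac{341}{180}+44w}\,dw\notag\\
&=\frac{93\kappa_0}{44}\Bigl(\frac{133}{144}\log\frac{79}{67}+\frac1{60}\Bigr)<0.3569\,\kappa_0 .\label{S2}
\end{align}

\subsection{The sum $S_3$}
For $n\in\cB_3$ we have $w_{\epsilon^2}(n)\le y_1<w_z(n)$. So there is a prime $p=x^u$, with $\epsilon^2\le u<z$ and $p\,\|\,f(n)$, such that
$$w_u(n)\le y_1<w_u(n)+u.$$
Take $b=p$, $m=f_u(n)/p$ and $u_1=u_2=\sigma=u$. Up to $o(1)$ we have $y_1<w\le y_1+u$. The masses $\rho(p)/p$ converge to $du/u$, and so
$$S_3\lesssim\frac{31}{30}\cdot93\kappa_0\int_0^{1/90}\int_{1/15}^{1/15+u}\frac{dw}{1+44w+34u}\,\frac{du}u .$$
The integrand is convex in $w$, so the trapezium rule gives an upper bound:
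\begin{align}
S_3&\lesssim\frac{31}{30}\cdot\frac{93\kappa_0}2\int_0^{1/90}\Bigl(\frac1{\frac{59}{15}+34u}+\frac1{\frac{59}{15}+78u}\Bigr)du\notag\\
&=\frac{961\kappa_0}{20}\Bigl(\frac1{34}\log\frac{388}{354}+\frac1{78}\log\frac{432}{354}\Bigr)<0.2523\,\kappa_0 .\label{S3}
\end{align}

\subsection{Proof of Theorem \ref{t1}}
Adding \eqref{S0}, \eqref{S1}, \eqref{S2} and \eqref{S3} gives
$$S_0+S_1+S_2+S_3\lesssim0.1835+1.0031\cdot0.7766<0.9626 .$$
Now $29/30-0.9626>0.00406$. The errors that tend to zero with $\epsilon$ do not depend on $f$. Hence, for a sufficiently small absolute $\epsilon$, Lemma \ref{reduction} gives $\#\cG\ge x/500$ for all $x\ge x_0(f)$. This is the theorem, with $c=1/30+\epsilon/4$. The bound for $P(x,f)$ follows on replacing $x$ by $x/2$. \qed

\begin{thebibliography}{99}
\bibitem{BHPT} I. B\'ar\'any, G. Harcos, J. Pach and G. Tardos, Covering lattice points by subspaces, \emph{Period. Math. Hungar.} 43 (2001), 93--103.
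\bibitem{CG} A. Y. Cheer and D. A. Goldston, A differential delay equation arising from the sieve of Eratosthenes, \emph{Math. Comp.} 55 (1990), 129--141.
\bibitem{DM} C. Dartyge and J. Maynard, On the largest prime factor of quartic polynomial values: the cyclic and dihedral cases, \emph{J. Eur. Math. Soc.} (2025); arXiv:2212.03381.
\bibitem{Erm} I. Ermoshin, The largest prime factor of an irreducible cubic polynomial, \emph{Comb. Number Theory} 15 (2026), 193--216; arXiv:2602.03642.
\bibitem{FI} J. Friedlander and H. Iwaniec, \emph{Opera de Cribro}, Amer. Math. Soc. Colloq. Publ. 57, 2010.
\bibitem{Gr} G. Greaves, Power-free values of binary forms, \emph{Quart. J. Math. Oxford} 43 (1992), 45--65.
\bibitem{HB} D. R. Heath-Brown, The largest prime factor of $X^3+2$, \emph{Proc. London Math. Soc.} (3) 82 (2001), 554--596.
\bibitem{He} E. Hecke, Eine neue Art von Zetafunktionen und ihre Beziehungen zur Verteilung der Primzahlen II, \emph{Math. Z.} 6 (1920), 11--51.
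\bibitem{Ho2} C. Hooley, On the greatest prime factor of a quadratic polynomial, \emph{Acta Math.} 117 (1967), 281--299.
\bibitem{Ho3} C. Hooley, On the greatest prime factor of a cubic polynomial, \emph{J. Reine Angew. Math.} 303/304 (1978), 21--50.
\bibitem{Hu} X. Hu, Large prime factors of irreducible polynomial values, preprint, 2026; as described in \cite[Remark 1.2]{Lee}.
\bibitem{Irv} A. J. Irving, The largest prime factor of $X^3+2$, \emph{Acta Arith.} 171 (2015), 67--80.
\bibitem{Ka} Y. R. Katznelson, Singular matrices and a uniform bound for congruence groups of $SL_n(\Z)$, \emph{Duke Math. J.} 69 (1993), 121--136.
\bibitem{Lee} Y. Lee, Explicit bounds for large prime factors of values of irreducible polynomials, arXiv:2612.42998.
\bibitem{MR} K. Matom\"aki and M. Radziwi\l\l, Multiplicative functions in short intervals, \emph{Ann. of Math.} 183 (2016), 1015--1056.
\bibitem{Ten} G. Tenenbaum, Sur une question d'Erd\H{o}s et Schinzel, II, \emph{Invent. Math.} 99 (1990), 215--224.
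\bibitem{Wu} J. Wu, Chen's double sieve, Goldbach's conjecture and the twin prime problem, \emph{Acta Arith.} 114 (2004), 215--273.
\end{thebibliography}
\end{document}
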